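\documentclass[11pt,a4paper]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=2.75cm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{problem}{Problem}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{claim}[theorem]{Claim}
\newenvironment{poc}{\begin{proof}[Proof of claim]}{\end{proof}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cB}{\mathcal{B}}

\title{Polynomially long cycles in Hamiltonian graphs and tough graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a deterministic polynomial time algorithm which finds a cycle of length at least $n^c$ in every Hamiltonian graph on $n$ vertices, where $c>0$ is an absolute constant. The best previous guarantee was $n^{\Omega(1/\log\log n)}$, due to Feder and Motwani [\emph{SODA}, 2005]. For directed graphs, no guarantee of the form $n^c$ is possible unless $\mathrm{P}=\mathrm{NP}$.

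The same method determines how much toughness forces a cycle of polynomial length. For every $t>2$, all $t$-tough graphs have a cycle of length $n^{\Omega_t(1)}$, whereas there are $2$-tough graphs in which every cycle has length $O(\log^2 n)$.
\end{abstract}

\section{Introduction}
Finding a longest cycle is one of the oldest problems in algorithmic graph theory, and its approximability is notoriously poorly understood. This has motivated a search for hypotheses under which long paths and cycles can be found efficiently. Pak~\cite{Pak} showed that rapid mixing of the random walk is one such hypothesis. Chakraborti, Kim, Kim, Kim and Liu~\cite{CKKKL} improved his result: if the walks from $\epsilon n$ vertices of a regular $n$-vertex graph mix in time $\tau$, then a cycle of length $\Omega(\epsilon n/\tau)$ can be found in polynomial time. Strong existence theorems have since been proved under expansion~\cite{BJ} and under symmetry~\cite{MZ}.

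All of these results assume that the graph has a good deal of global structure. The question behind them is what can be done when we only know that a long cycle exists. Its basic case, studied since the work of Karger, Motwani and Ramkumar~\cite{KMR}, is the following.

\begin{problem}\label{prob}
Given a Hamiltonian graph on $n$ vertices, can one find a cycle of length $n^{\Omega(1)}$ in polynomial time?
\end{problem}

In this paper, we answer Problem~\ref{prob} affirmatively.

\subsection{Long cycles in Hamiltonian graphs}
Early algorithms found paths of length $\Omega(\log n)$~\cite{KMR} and $\Omega((\log n/\log\log n)^2)$~\cite{Vis} in Hamiltonian graphs. Gabow~\cite{Gab} was the first to pass every power of the logarithm, and Gabow and Nie~\cite{GN} obtained length $\exp(\Omega(\sqrt{\log L}))$ in any graph with a cycle of length $L$. For Hamiltonian graphs, the best bound we are aware of is $n^{\Omega(1/\log\log n)}$, by Feder and Motwani~\cite{FM}. They derived it from the following theorem, which extends work of Feder, Motwani and Subi~\cite{FMS}. A graph is \emph{$3$-cyclable} if any three of its vertices lie on a common cycle.

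\begin{theorem}[\cite{FM}]\label{thm:FM}
Given a graph of maximum degree $d$ which has a $3$-cyclable minor on $k$ vertices, one can find a cycle of length $k^{\Omega(1/\log d)}$ in polynomial time.
\end{theorem}

Our main result gives polynomial length with no restriction on the degrees.

\begin{theorem}\label{thm:main}
There are a constant $c>0$ and a deterministic polynomial time algorithm which, given a Hamiltonian graph on $n$ vertices, finds a cycle of length at least $n^c$.
\end{theorem}

Theorem~\ref{thm:main} separates the undirected problem from the directed one. Indeed, Bj\"orklund, Husfeldt and Khanna~\cite{BHK} proved that, for every $c>0$, finding a cycle of length $n^c$ in a Hamiltonian digraph is NP-hard. The conclusion cannot be improved to linear length unless $\mathrm{P}=\mathrm{NP}$, even for cubic graphs~\cite{BST}. Our value of $c$ is very small, and we have not tried to optimise it. We also do not settle the more general question of whether a cycle of length $L^{\Omega(1)}$ can be found whenever one of length $L$ exists.

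Theorem~\ref{thm:main} follows at once by applying Theorem~\ref{thm:FM} to the subgraph given by the next result.

\begin{theorem}\label{thm:sparse}
There are a constant $\Delta^*$ and a deterministic polynomial time algorithm which, given a Hamiltonian graph, finds a $3$-cyclable spanning subgraph of maximum degree at most $\Delta^*$.
\end{theorem}

To prove Theorem~\ref{thm:sparse}, we start with a spanning tree of low degree and add edges which destroy the small separations that prevent $3$-cyclability. A linear program does this fractionally with bounded degrees, and the difficulty is to round its solution. Independent rounding needs logarithmic degrees, which cost a factor $\log\log n$ in the exponent. Iterated rounding avoids this loss for laminar families, but our separations cross, and those on which the fractional solution is large need not be closed under uncrossing. We encode the separations as intervals in boundedly many linear orders. We then show that all intervals of large weight can be dealt with by rounding on four laminar families.

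\subsection{Long cycles in tough graphs}
A graph is \emph{$t$-tough} if at least $tq$ vertices must be deleted to leave $q\ge2$ components. Toughness allows separators of constant size, so it is compatible with very slow mixing. Chv\'atal~\cite{Chv} conjectured that some constant toughness forces a Hamilton cycle, and Bauer, Broersma and Veldman~\cite{BBV} showed that this constant would have to be at least $9/4$. Broersma, van den Heuvel, Jung and Veldman~\cite{BHJV} proved that $3$-connected graphs of fixed positive toughness have cycles of logarithmic length. We know of no earlier polynomial bound for any constant toughness. Our second main result gives one, in exactly the range in which it holds.

\begin{theorem}\label{thm:tough}
\begin{enumerate}
\item[\rm(i)] For every $t>2$, each $t$-tough graph on $n\ge4$ vertices has a $3$-connected spanning subgraph of maximum degree $O(t/(t-2))$, and a cycle of length $n^{\Omega_t(1)}$. Both can be found in polynomial time.
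\item[\rm(ii)] For infinitely many $n$, there is a $2$-tough graph on $n$ vertices in which every cycle has length $O(\log^2n)$.
\end{enumerate}
\end{theorem}

\medskip\noindent\textbf{Organization.} Section~\ref{sec:prelim} collects facts about connectivity and a rounding lemma. Theorem~\ref{thm:sparse} is proved in Section~\ref{sec:ham}, and Theorem~\ref{thm:tough} in Section~\ref{sec:tough}.

\section{Preliminaries}\label{sec:prelim}
A \emph{$k$-separation} of a graph $H$ is a partition $(A,Z,B)$ of $V(H)$ such that $|Z|=k$, the sets $A$ and $B$ are nonempty, and $H$ has no edge between $A$ and $B$. A pair of vertices \emph{crosses} it if one lies in $A$ and the other in $B$. If $H$ is $k$-connected, then each vertex of $Z$ has neighbours in both $A$ and $B$.

All weights are nonnegative rationals. For a weighting $x$ of the edges of a graph, $x(A,B)$ is the total weight between $A$ and $B$, and the \emph{degree} of $x$ is the largest total weight at a vertex. A family of sets is \emph{laminar} if any two members are nested or disjoint. The \emph{children} of a member are the maximal members properly contained in it.

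\begin{lemma}\label{lem:three}
In a $3$-connected graph $R$, any three objects, each a vertex or an edge, lie on a common cycle, unless they are three edges which have a common end or form an edge cut.
\end{lemma}

\begin{proof}
For three independent edges this is a result of Lov\'asz~\cite[Problem 6.67]{Lov}. Consider edges $uv$, $vw$ and $e$, where $v\notin e$. If $e=uw$, they form a triangle. Otherwise, take a cycle through $uw$ and $e$ in the $2$-connected graph $(R-v)+uw$, and replace $uw$ by $uvw$. Any two edges lie on a cycle as well.

If some objects are vertices, treat them one at a time. For a vertex not on the edges prescribed so far, prescribe one of its edges instead. If this is the third prescribed edge, at most one choice creates a common end. At most one choice creates an edge cut, since the symmetric difference of two such cuts would be a cut with two edges. So a valid choice remains.
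\end{proof}

We use Tutte's decomposition of a $2$-connected graph $H$~\cite{Tut,CE}, which can be computed in linear time~\cite{HT}. It is a tree $\cT$ with a multigraph on a subset of $V(H)$, the \emph{torso}, at each node. Every torso is a $3$-connected simple graph, a cycle, or a \emph{bond} (at least three parallel edges), and no two cycles are adjacent in $\cT$. Each edge of $H$ is a \emph{real} edge of exactly one torso. The other torso edges are \emph{virtual}. They correspond to the edges of $\cT$, and each belongs to the torsos at the two ends of its tree edge.

Fix a node $s$ and an edge $g$ of its torso. If $g$ is real, let $E_g=\{g\}$. If $g$ is virtual, call the nodes in the component of $\cT-g$ not containing $s$ the nodes \emph{behind} $g$, and let $E_g$ be the set of their real edges. Let $C_g$ be the set of vertices incident with $E_g$, other than the ends of $g$. The following properties are standard.
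\begin{enumerate}
\item[(T1)] The sets $E_g$ partition $E(H)$, and the sets $C_g$ partition the vertices outside the torso of $s$. The nodes whose torsos contain a vertex $v$ form a subtree $\cT_v$, whose edges are the virtual edges at $v$.
\item[(T2)] The ends of $g$ are joined by a path in $E_g$, which can be chosen through any given vertex of $C_g$.
\item[(T3)] For every $2$-separation $(A,Z,B)$ of $H$, the set of edges meeting $A$ equals $\bigcup_{g\in\Gamma}E_g$ for some set $\Gamma$ of edges of one torso. Here $\Gamma$ consists of all its edges but one, or is a path in a cycle, or is a subset of a bond.
\end{enumerate}
We also have
\begin{equation}\label{eq:copies}
|V(\cT_v)|\le 3d_H(v).
\end{equation}
Indeed, if $d_s$ is the degree of $v$ in the torso of $s\in\cT_v$, then (T1) gives $\sum_s(d_s-2)=d_H(v)-2$. As $d_s\ge3$ for torsos other than cycles, their values $d_s$ sum to at most $3(d_H(v)-2)$. Every edge of $\cT_v$ is counted in this sum.

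Our last tool is proved by iterated rounding and token counting, in the manner of~\cite{BF,Jain,LNSS}. Consider a multiset of arcs between distinct elements of a finite set $P$. For $L\subseteq P$, let $\partial^+L$ be the set of arcs with tail in $L$ and head outside $L$, and let $\partial L$ be the set of arcs with exactly one end in $L$.

\begin{lemma}\label{lem:laminar}
Let $w$ be a weighting of the arcs and $\cL$ a laminar family of subsets of $P$. Call \emph{rows} the sets $\partial\{p\}$ for $p\in P$, together with either all the sets $\partial^+L$ or all the sets $\partial L$, for $L\in\cL$. In polynomial time one can find integers $z_a\in\{\lfloor w_a\rfloor,\lceil w_a\rceil\}$ such that $|z(R)-w(R)|<9$ for every row $R$.
\end{lemma}

\begin{proof}
Start with $z=w$. An arc $a$ is \emph{fractional} if $z_a\notin\mathbb Z$, and a row is \emph{active} if it contains at least $9$ fractional arcs. Keeping the integer coordinates fixed, move $z$ to a vertex of the polytope given by
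\[
\lfloor w_a\rfloor\le z_a\le\lceil w_a\rceil\ \text{ for all }a,\qquad \lfloor w(R)\rfloor\le z(R)\le\lceil w(R)\rceil\ \text{ for all active }R,
\]
and repeat. When a row ceases to be active, its error is less than $1$, and afterwards at most $8$ of its coordinates move, each by less than $1$. So it suffices to show that each step reduces the number $m\ge1$ of fractional arcs.

Suppose not. Then there are $m$ active rows which have integer value and are linearly independent on the fractional arcs. Say $d$ of them are the rows $\partial\{p\}$ for $p\in P'$, and the others come from a subfamily $\cB\subseteq\cL$ with $\ell$ minimal members. Of the $2m$ ends of fractional arcs, let $h$ lie in $P'$ or in a minimal member of $\cB$. As the rows are active, $h\ge9\max\{d,\ell\}>0$.

At most $\ell$ members of $\cB$ have two or more children. Suppose that $L\in\cB$ has a single child $L'$. Their rows differ on the fractional arcs and both have integer value, so they differ in at least two fractional arcs. Each such arc has an end in $L\setminus L'$. The sets $L\setminus L'$ are disjoint from each other and from the minimal members, and at most $d$ of them meet $P'$. Hence
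\[
m\le d+2\ell+d+\tfrac12(2m-h).
\]
This gives $h\le4d+4\ell$, a contradiction.
\end{proof}

\section{Small separations and long cycles}\label{sec:ham}
We first reduce Theorem~\ref{thm:sparse} to the following rounding theorem, which is proved at the end of the section.

\begin{theorem}\label{thm:cover}
Fix $\Delta$ and $k\in\{1,2\}$. Let $H$ be a spanning subgraph of $G$ with maximum degree at most $\Delta$, which is a tree if $k=1$ and $2$-connected if $k=2$. Let $x$ be a weighting of $E(G)$ of degree at most $b$. In polynomial time one can find $F\subseteq E(G)$, of maximum degree at most $2^{\Delta+2}(\Delta+1)(144b+9)$, such that every $k$-separation $(A,Z,B)$ of $H$ with $x(A,B)\ge1$ is crossed by an edge of $F$.
\end{theorem}

The configurations below come from the characterisation of $3$-cyclable graphs by Watkins and Mesner~\cite{WM}.

\begin{defn}
A \emph{configuration} consists of disjoint nonempty vertex sets $C_1,C_2,C_3$ and vertices $a_i\ne b_i$, $i\in\{1,2,3\}$, outside their union. It is of one of two types.
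\begin{enumerate}
\item[(I)] We have $a_1=a_2=a_3$.
\item[(II)] The vertices outside $C_1\cup C_2\cup C_3$ are partitioned into $A\supseteq\{a_1,a_2,a_3\}$ and $B\supseteq\{b_1,b_2,b_3\}$.
\end{enumerate}
An edge \emph{breaks} the configuration if it joins some $C_i$ to a vertex outside $C_i\cup\{a_i,b_i\}$. In type (II), the edges between $A$ and $B$ other than $a_1b_1,a_2b_2,a_3b_3$ break it as well. An \emph{obstruction} of $H$ is a configuration broken by no edge of $H$.
\end{defn}

\begin{lemma}\label{lem:break}
Every Hamilton cycle $Q$ has an edge breaking any given configuration.
\end{lemma}

\begin{proof}
Suppose not. Then $Q-\{a_i,b_i\}$ has vertices both in and outside $C_i$, and no edge between them. So it consists of two paths, one of which has vertex set $C_i$. Therefore $a_ib_i\notin E(Q)$, and $Q$ has exactly one edge between $a_i$ and $C_i$. In type (I), the vertex $a_1$ now has three edges in $Q$. In type (II), exactly three edges of $Q$ leave $A$. Both are impossible.
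\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sparse}]
Let $G$ be Hamiltonian. We construct spanning subgraphs $H_0\subseteq H_1\subseteq H_2\subseteq H_3$ of $G$, each with maximum degree bounded by an absolute constant.

\medskip\noindent\textbf{Step 1: cut vertices.} The algorithm of F\"urer and Raghavachari~\cite{FR} finds a spanning tree whose maximum degree exceeds the minimum possible by at most one. So we get a tree $H_0$ of maximum degree at most $3$. By linear programming, find a weighting of $E(G)$ of degree at most $2$ which puts weight at least $1$ across every $1$-separation of $H_0$. A Hamilton cycle shows that one exists. Adding the edges given by Theorem~\ref{thm:cover} yields a $2$-connected graph $H_1$. (See~\cite{EV,FNR} for other algorithms for low-degree $2$-connected subgraphs.)

\medskip\noindent\textbf{Step 2: $2$-separations.} Deleting at most six vertices from $H_1$ leaves boundedly many components. In an obstruction, each component left by deleting the $a_i$ and $b_i$ lies in a single part. Hence $H_1$ has $O(n^6)$ obstructions, and we can list them. By Lemma~\ref{lem:break} and linear programming, we find a weighting $x$ of $E(G)$ of degree at most $2$ such that
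\begin{equation}\label{eq:LP}
\text{the edges breaking any obstruction of $H_1$ have total weight at least $1$.}
\end{equation}
Apply Theorem~\ref{thm:cover} to $H_1$ and $12x$, and add the resulting edges to obtain $H_2$. Separations and obstructions of $H_2$ are also separations and obstructions of $H_1$. So \eqref{eq:LP} applies to $H_2$, and
\begin{equation}\label{eq:light}
x(A,B)<\tfrac1{12}\quad\text{for every $2$-separation $(A,Z,B)$ of $H_2$.}
\end{equation}

Take the Tutte decomposition $\cT$ of $H_2$, and call an edge $g$ of a torso \emph{loaded} if $C_g\neq\varnothing$. Let $g_i=a_ib_i$, $i\in\{1,2,3\}$, be loaded edges of one torso, and put $C_i=C_{g_i}$. By \eqref{eq:light}, the edges which join some $C_i$ to a vertex outside $C_i\cup\{a_i,b_i\}$ have total weight less than $1/4$. Applying \eqref{eq:LP} to type (I), we conclude that
\begin{equation}\label{eq:claw}
\text{no three loaded edges of a torso have a common end.}
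\end{equation}
Call $\{g_1,g_2,g_3\}$ a \emph{bad cut} if it is an edge cut of a $3$-connected torso. Let $A_0$ and $B_0$ be its sides, with $a_i\in A_0$ and $b_i\in B_0$. Let $A$ be the union of $A_0$ and the sets $C_g$ for torso edges $g\subseteq A_0$, and define $B$ likewise. This is an obstruction of type (II). Call the edges of $G$ between $A$ and $B$, other than the $a_ib_i$, \emph{useful} for the bad cut. By \eqref{eq:LP}, their total weight exceeds $3/4$.

\medskip\noindent\textbf{Step 3: bad cuts.} We now deal with all bad cuts at once.

\begin{claim}\label{cl:useful}
In polynomial time one can find $F\subseteq E(G)$ of bounded maximum degree which contains a useful edge for every bad cut.
\end{claim}

\begin{poc}
Let $P$ be the set of pairs $(s,v)$ with $s\in\cT_v$. Let $uv\in E(G)$ be such that no torso has an edge joining $u$ and $v$. By (T1), the subtrees $\cT_u$ and $\cT_v$ share at most one node, so there is a unique closest pair $s\in\cT_u$, $s'\in\cT_v$. Represent $uv$ by an arc of weight $72x_{uv}$ between $(s,u)$ and $(s',v)$. Its direction will not matter.

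Fix a node $s$. For an edge $g$ of its torso, let $P_g$ be the set of pairs whose node is behind $g$ (so $P_g=\varnothing$ if $g$ is real). If the arc of $uv$ is in $\partial P_g$, then $\cT_u$ and $\cT_v$ lie in different components of $\cT-g$, so $uv$ crosses the $2$-separation determined by $g$. By \eqref{eq:light}, $\partial P_g$ has weight less than $6$. For a bad cut at $s$, put
\[
P_A=\{(s,v):v\in A_0\}\cup\bigcup_{g\subseteq A_0}P_g,
\]
and define $P_B$ likewise. The sets $P_A,P_B,P_{g_1},P_{g_2},P_{g_3}$ partition $P$.

We check that the arcs between $P_A$ and $P_B$ represent exactly the useful edges. A pair in $P_A$ has its vertex in $A$, and a pair in $P_B$ has its vertex in $B$. So each such arc represents a useful edge. Conversely, let $uv$ be useful, with $u\in A$ and $v\in B$. It has an arc, because a torso edge between $A$ and $B$ must join some $a_i$ to $b_i$. Suppose that the end of this arc at $u$ lies in $P_{g_i}$. Then $u=a_i$, so $s\in\cT_u$. By the choice of the closest pair, $\cT_v$ has a node behind $g_i$. This forces $v=b_i$, which is excluded. So this end is in $P_A$, and by symmetry the other end is in $P_B$. In particular, $\partial P_A$ has weight more than $54$.

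Fix a vertex in each $3$-connected torso, and name the sides of its bad cuts so that this vertex lies in $B_0$. Minimum edge cuts of odd size do not cross, so the sets $A_0$ in a torso form a laminar family. Hence so do all the sets $P_g$ and $P_A$ defined at one node. Now take two such sets $Y$ and $Y'$, defined at distinct nodes $s$ and $s'$. Let $g$ be the virtual edge at $s$ leading towards $s'$, and $g'$ the one at $s'$ leading towards $s$. Then $Y$ or its complement lies in $P\setminus P_g$, and $Y'$ or its complement lies in the disjoint set $P\setminus P_{g'}$. Therefore, if we replace every set containing one fixed element of $P$ by its complement, all our sets form a laminar family. This replacement does not change the sets $\partial Y$.

Apply Lemma~\ref{lem:laminar}, and let $F$ consist of the edges whose arcs $a$ have $z_a\ge1$. For each bad cut, $z(\partial P_A)>45$ and $z(\partial P_{g_i})<15$ for all three $i$. So some arc between $P_A$ and $P_B$ is chosen. Each element of $P$ is an end of fewer than $144+9$ chosen arcs, and \eqref{eq:copies} then bounds the degrees of $F$.
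\end{poc}

Let $H_3=H_2\cup F$. It remains to find a cycle of $H_3$ through given vertices $y_1,y_2,y_3$. Orient an edge $g$ of $\cT$ away from its end $s$ if the set $C_g$ defined at $s$ contains at least two of the $y_i$. No edge is oriented both ways, so some node $s$ has no outgoing edge. Let $R$ be its torso. Each $y_i$ is a vertex of $R$ or lies in $C_{g_i}$, where the $g_i$ are distinct loaded edges of $R$. By (T2), a cycle of $R$ through these vertices and edges gives a cycle of $H_2$ through $y_1,y_2,y_3$.

Such a cycle of $R$ exists trivially if $R$ is a cycle, and by \eqref{eq:claw} if $R$ is a bond. If $R$ is $3$-connected, it exists by Lemma~\ref{lem:three} and \eqref{eq:claw}, unless $\{g_1,g_2,g_3\}$ is a bad cut. In that case, take a useful edge $uv\in F$ with $u\in A$ and $v\in B$. If $u\in C_g$ for some $g\subseteq A_0$, subdivide $g$ with the vertex $u$. Do the same for $v$, and add the edge $uv$. These standard operations preserve $3$-connectivity~\cite{Tut}. The graph $R-\{g_1,g_2,g_3\}$ has exactly two components, and $uv$ joins them. So Lemma~\ref{lem:three} gives a cycle through $g_1,g_2,g_3$ in the new graph. By (T2), $H_3$ contains a subdivision of the new graph in which $g_i$ becomes a path through $y_i$. This gives the required cycle.
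\end{proof}

We now turn to Theorem~\ref{thm:cover}. Its core is the following statement about intervals.

\begin{lemma}\label{lem:interval}
Consider weighted arcs on $P=\{1,\dots,N\}$ such that each $\partial\{p\}$ has weight at most $\beta$. In polynomial time one can find a set of arcs, with at most $4(\beta+9)$ ends at each element of $P$, which meets $\partial^+I$ for every interval $I$ such that $\partial^+I$ has weight at least $72$.
\end{lemma}

\begin{proof}
We treat the arcs pointing left and those pointing right separately. By symmetry, it suffices to assume that every head is smaller than its tail, and to handle the intervals for which $\partial^+I$ has weight at least $36$, using at most $2(\beta+9)$ ends at each element. Call these intervals \emph{heavy}.

First, for each $p$ whose outgoing arcs have total weight more than $9$, lower their weights to a total of exactly $9$, removing weight from the arcs with the nearest heads first. Discard arcs of weight zero. If an arc of $\partial^+I$ with tail $p$ has lost weight, then all remaining arcs with tail $p$ lie in $\partial^+I$. So a heavy interval $I$ either is still heavy, or satisfies $\partial^+\{p\}\subseteq\partial^+I$ for some $p$ such that $\partial^+\{p\}$ has weight $9$.

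We now sweep through the times $i=N,N-1,\dots,1$, maintaining a stack of \emph{markers}. At the end of time $i$ these are, from top to bottom, $i\le j_1<\dots<j_r=N$. They divide $[i,N]$ into \emph{blocks} $[i,j_1],(j_1,j_2],\dots,(j_{r-1},j_r]$. The \emph{load} of a set at time $i$ is the weight of the arcs with tail in that set and head smaller than $i$. At time $i$, do the following.
\begin{enumerate}
\item If the stack is empty, or the old top block $[i+1,j_1]$ has load at least $9$, push the marker $i$. Otherwise $i$ joins the top block.
\item While $r\ge2$ and $[i,j_2]$ has load less than $9$, pop the top marker.
\item If $r\ge2$, put $J_i=[i,j_2]$.
\end{enumerate}
Every block always has load less than $18$. Indeed, the load of a fixed set does not increase as the sweep proceeds, a single element has load at most $9$, and a block formed by popping has load less than $9$. Suppose that $[i,j]$ is still heavy. Then $J_i$ is defined, and its load, which is the weight of $\partial^+J_i$, lies in $[9,36)$. It follows that $J_i\subseteq[i,j]$, and so $\partial^+J_i\subseteq\partial^+[i,j]$.

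A marker $j$ can be pushed only at time $j$, and it keeps its height in the stack until it is popped. Colour $J_i$ by the parity of the height of its right end. Suppose that $J_{i'}=[i',j']$ and $J_i=[i,j]$ are neither nested nor disjoint, say $i'<i\le j'<j$. The marker $j'$ was pushed at time $j'$ and is still present at time $i'$, so it is present at the end of time $i$. At that moment $j$ is the second marker, so $j'$ is the top one. Hence the two intervals have different colours, and each colour class is laminar.

Apply Lemma~\ref{lem:laminar}, with rows $\partial^+L$, to each colour class together with all singletons. Take the arcs with $z_a\ge1$ in either application. Every row of weight at least $9$ contains such an arc, and the bound on the number of ends follows from the rows $\partial\{p\}$.
\end{proof}

The next lemma turns separations into intervals. It includes a rule for placing the head of an arc, which ensures that edges ending in the separator are not counted as crossing.

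\begin{lemma}\label{lem:layout}
Let $k$, $\Delta$ and $H$ be as in Theorem~\ref{thm:cover}. In polynomial time one can find $2^\Delta$ linear orders of $V(H)\cup E(H)$, and an edge $e(u,v)$ of $H$ incident with $v$ for each ordered pair of distinct vertices $u,v$, with the following property. For every $k$-separation $(A,Z,B)$ of $H$, possibly after exchanging $A$ and $B$:
\begin{enumerate}
\item[\rm(a)] the set $I$ consisting of $A$ and the edges of $H$ meeting $A$ is an interval in one of the orders;
\item[\rm(b)] for $u\in A$ and $v\ne u$, we have $e(u,v)\notin I$ if and only if $v\in B$.
\end{enumerate}
\end{lemma}

\begin{proof}
The orders are indexed by the sets $\sigma\subseteq\{1,\dots,\Delta\}$. No edge of $H$ at a vertex of $B$ meets $A$. So for (b) we only need $e(u,v)\in I$ when $u\in A$ and $v\in A\cup Z$.

Let $k=1$. Root the tree $H$ and number the children of each vertex. List the subtree of $v$ by writing $v$, and then, for each child $v'$, the edge $vv'$ followed by the list of $v'$. The children with numbers in $\sigma$ come first. Let $e(u,v)$ be the last edge of the path from $u$ to $v$. Choose $A$ not to contain the root. Then $A$ is the union of the subtrees of some children of the vertex in $Z$, and (a) and (b) follow.

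Let $k=2$. Root the Tutte decomposition at the node containing a fixed edge $e_0\in E(H)$. The \emph{parent edge} of the root is $e_0$, and that of any other node is the virtual edge leading towards the root. The remaining torso edges are \emph{child edges}. Number the child edges of each bond; there are at most $\Delta$ of them. Let $H_s$ be the subgraph formed by the sets $E_g$ for the child edges $g$ of $s$. The vertices of $H_s$ other than the ends of the parent edge are \emph{interior} at $s$.

We list the edges and interior vertices of $H_s$ recursively. For a child edge $g$, let $\Lambda(g)$ be $g$ itself if $g$ is real, and the list of the corresponding child node otherwise. If the torso is a cycle whose child edges form the path $g_1,v_1,g_2,\dots,v_{m-1},g_m$, the list is
\[
\Lambda(g_1),\,v_1,\,\Lambda(g_2),\,\dots,\,v_{m-1},\,\Lambda(g_m).
\]
Otherwise, concatenate the lists $\Lambda(g)$ and append the torso vertices not on the parent edge. In a bond, the child edges with numbers in $\sigma$ come first. Finally, append $e_0$ and its ends to the list of the root.

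Given a $2$-separation, choose $A$ not to meet $e_0$. By (T3), the edges meeting $A$ form the set $\bigcup_{g\in\Gamma}E_g$, where $\Gamma$ is a set of child edges of some node $s'$. Either $\Gamma$ contains all of them, or it is a path in a cycle, or it is a subset of a bond. Since $A$ is the set of vertices all of whose edges lie in this union, (a) holds in each case.

To define $e(u,v)$, we may assume that $u\notin e_0$. The nodes at which $u$ is interior form a path starting at the root. Let $s$ be the last node on this path with $v\in V(H_s)$. Choose a child edge $g$ of $s$ such that $E_g$ contains an edge at $v$, and let $e(u,v)$ be such an edge. If the torso is a cycle and there are two choices for $g$, take the one on the same side of $v$ as $u$ along the path of child edges.

Let $u\in A$ and $v\in A\cup Z$. Then $v$ is incident with an edge of $I$. So $u$ is interior at $s'$ and $v\in V(H_{s'})$, which means that $s'$ is $s$ or an ancestor of $s$. If $s'\ne s$, let $g'$ be the child edge of $s'$ leading towards $s$. Then $u\in C_{g'}$, so $g'\in\Gamma$ and $e(u,v)\in E_{g'}\subseteq I$.

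Now let $s'=s$. We need $g\in\Gamma$. This is clear if $\Gamma$ contains all child edges, or if $v\in C_g$. So assume that $v$ is a vertex of the torso, which is a bond or a cycle. In a bond, $u$ would be interior at a child node whose subgraph contains $v$, contrary to the choice of $s$. In a cycle, $\Gamma$ is a path which contains $v$, and $u$ is an inner vertex of this path or lies in $C_{g''}$ for some $g''\in\Gamma$. So $\Gamma$ contains the edge at $v$ on the side of $u$, which is $g$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cover}]
Let $P=V(H)\cup E(H)$. For each $uv\in E(G)$, create an arc from $u$ to $e(u,v)$ and an arc from $v$ to $e(v,u)$, both of weight $72x_{uv}$. Each $\partial\{p\}$ has weight at most $144b$. Apply Lemma~\ref{lem:interval} in each order given by Lemma~\ref{lem:layout}, and let $F$ consist of the edges which have a chosen arc.

For a $k$-separation with interval $I$, property (b) says that $\partial^+I$ consists of one arc for each edge of $G$ between $A$ and $B$. Its weight is $72x(A,B)$, so an edge of $F$ crosses the separation if $x(A,B)\ge1$. Each arc of an edge at $v$ has an end at $v$ or at one of the edges of $H$ incident with $v$. This gives the bound on the degrees.
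\end{proof}

\section{Toughness above two vs toughness two}\label{sec:tough}
In this section, we prove Theorem~\ref{thm:tough}. There is no longer a Hamilton cycle to supply a weighting, so we construct one by duality.

\begin{lemma}\label{lem:frac}
Let $k$, $\Delta$, $H$ and $G$ be as in Theorem~\ref{thm:cover}, where $G$ has at least four vertices and is $t$-tough for some $t>k$. Then $E(G)$ has a weighting $x$ of degree $O_\Delta(t/(t-k))$ with $x(A,B)\ge1$ for every $k$-separation $(A,Z,B)$ of $H$.
\end{lemma}

\begin{proof}
Call $F\subseteq E(G)$ a \emph{cover} if every $k$-separation of $H$ is crossed by one of its edges. By toughness, $E(G)$ is a cover. By the minimax theorem, it suffices to find, for every nonnegative vector $(\pi_v)_{v\in V(G)}$, a cover $F$ with
\[
\sum_v\pi_vd_F(v)\le O_\Delta\Big(\frac t{t-k}\Big)\sum_v\pi_v.
\]
A convex combination of covers is then the required weighting.

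Start with $F=E(G)$. Examine the edges $uv$ in non-increasing order of $\max\{\pi_u,\pi_v\}$, and delete an edge whenever what remains is a cover. For $\theta\ge0$, let $S_\theta=\{v:\pi_v>\theta\}$, and let $F_\theta$ be the set of edges of the final $F$ which meet $S_\theta$. Since
\[
\sum_v\pi_vd_F(v)\le2\int_0^\infty|F_\theta|\,d\theta\qquad\text{and}\qquad\sum_v\pi_v=\int_0^\infty|S_\theta|\,d\theta,
\]
it is enough to show that $|F_\theta|=O_\Delta(t/(t-k))\,|S|$, where $S=S_\theta\ne\varnothing$.

When an edge $f\in F_\theta$ was examined, all edges of $G-S$ were still present. So $f$ crosses a $k$-separation $(A_f,Z_f,B_f)$ of $H$ which is crossed by no edge of $G-S$ and no other edge of $F_\theta$. Name its sides as in Lemma~\ref{lem:layout}, and let $I_f$ be its interval. Write $f=uv$ with $u\in A_f$, and put $p_f=u$ and $q_f=e(u,v)$. Then $p_f\in I_f$ and $q_f\notin I_f$, and by property (b),
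\begin{equation}\label{eq:private}
f'\ne f\ \text{ and }\ p_{f'}\in I_f\quad\Longrightarrow\quad q_{f'}\in I_f.
\end{equation}
At the cost of a factor $2^{\Delta+1}$, we may consider only those $f$ for which $I_f$ is an interval in one fixed order, with $q_f$ on one fixed side of it, say the left. Let $m$ be their number. \emph{Mark} the vertices of $S$ and the edges of $H$ meeting $S$. There are $\mu\le(\Delta+1)|S|$ marked elements, and for every $f$ at least one of $p_f$ and $q_f$ is marked.

\begin{claim}\label{cl:unmarked}
At most $2+2|S|/(t-k)$ of the intervals $I_f$ contain no marked element.
\end{claim}

\begin{poc}
By \eqref{eq:private}, such an interval $I_f$ contains no $p_{f'}$ with $f'\ne f$. Sort these intervals by $p_f$ and keep every other one. This leaves $r$ pairwise disjoint intervals, which is at least half of them. Their sets $A_f$ are disjoint and avoid $S$. No edge of $H$ joins two of these sets, as it would lie in both intervals. Each vertex of $Z_f$ has a neighbour in $A_f$, so none of the sets $Z_f$ meets any of the sets $A_{f'}$. After deleting $S$ and these sets $Z_f$ from $G$, each $A_f$ is a nonempty union of components. Hence $r\le1$ or $tr\le|S|+kr$.
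\end{poc}

Let $K_f$ be the part of $I_f$ up to and including $p_f$. If $f'\ne f$ and $p_{f'}\in K_f$, then \eqref{eq:private} gives $K_{f'}\subseteq K_f$ and $q_{f'}\in K_f\setminus K_{f'}$. It follows that the $p_f$ are distinct and the $K_f$ form a laminar family. If $K_f$ has a single child $K_{f'}$, then $p_{f'}$ is marked or $K_f\setminus K_{f'}$ contains a marked element. So at most $2\mu$ members have a single child, and $m\le2\ell+2\mu$, where $\ell$ is the number of minimal members.

At most $\mu$ minimal members contain a marked element. Suppose that $K_f$ contains none but $I_f$ does, and let $y$ be the first marked element of $I_f$. No $p_{f'}$ lies strictly between $p_f$ and $y$, since by \eqref{eq:private} both $p_{f'}$ and $q_{f'}$ would be unmarked. So $y$ determines $f$, and there are at most $\mu$ such $f$. With Claim~\ref{cl:unmarked}, we get $\ell\le2\mu+2+2|S|/(t-k)$, which gives the required bound on $m$.
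\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:tough}]
(i) By a theorem of Win~\cite{Win}, every $1$-tough graph has a spanning tree of maximum degree at most $3$. So the algorithm of~\cite{FR} finds one of maximum degree at most $4$. Lemma~\ref{lem:frac} and Theorem~\ref{thm:cover} with $k=1$ extend it to a $2$-connected spanning subgraph whose degrees are bounded by an absolute constant. Applying them again with $k=2$ gives a $3$-connected spanning subgraph of maximum degree $O(t/(t-2))$. Both weightings can be found by linear programming. The subgraph is $3$-cyclable by Lemma~\ref{lem:three}, so Theorem~\ref{thm:FM} gives the cycle.

\medskip
(ii) We nest obstructions of type (II) along a tree and, as in~\cite{BBV}, add universal vertices. Let $T$ be the complete binary tree of depth $d$. For each node, take a prism, consisting of triangles $a_1a_2a_3$ and $b_1b_2b_3$ and \emph{rungs} $a_ib_i$. Assign distinct rungs to the edges of $T$ at that node. For each edge of $T$, add all four edges between its two rungs. Call this graph $G_0$. Obtain $G$ by adding two vertices adjacent to all other vertices. Then $d=\Theta(\log n)$, where $n=|V(G)|$.

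We first show that $G$ is $2$-tough. Call a pair of joined rungs, or an unassigned rung, a \emph{unit}. The units are cliques which partition $V(G_0)$, and the incidence graph of prisms and units is a tree. Let $S\subseteq V(G_0)$. In each prism, the triangle edges avoiding $S$ join its three units into $r\le3$ classes. If $S$ has at most one vertex in the prism, then $r=1$. If it has at most three, then one triangle keeps an edge, and $r\le2$. So $r-1$ is at most half the number of vertices of $S$ in the prism. As the incidence graph is a tree, $G_0-S$ has at most $1+\sum(r-1)\le(|S|+2)/2$ components. Any set disconnecting $G$ contains both added vertices, so $G$ is $2$-tough.

Now let $Q$ be a path in $G_0$. The nodes whose prisms meet $Q$ form a subtree $T'$ of $T$. Let $T''$ be the path of $T'$ between the nodes containing the ends of $Q$. Suppose that a node outside $T''$ has degree $3$ in $T'$. Let $C_i$ be the vertex set of the branch of $G_0$ attached to its rung $a_ib_i$, where both ends of $Q$ lie in $C_1$. The first and last vertices of $Q$ outside $C_1$ are $a_1$ and $b_1$, and the subpath $Q'$ between them avoids $C_1$. For $i\in\{2,3\}$, the path $Q'$ passes through $C_i$ exactly once, between $a_i$ and $b_i$. It therefore uses no rung of this prism. So it changes between the two triangles exactly twice, although its ends lie in different triangles. This is a contradiction.

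Hence $T'$ consists of $T''$ and at most three paths hanging from each node of $T''$. Every path of $T$ has at most $2d+1$ nodes, so $Q$ has $O(d^2)$ vertices. The vertices of $G_0$ on any cycle of $G$ are covered by two paths of $G_0$, and the result follows.
\end{proof}

\end{document}
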